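\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathrm{CC}}

\title{Dimension Drop for Hitting Distributions of Hypoelliptic Differential Equations Driven by Fractional Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Bourgain's theorem says that Brownian motion first hits any closed set in a fixed subset of positive codimension. We prove this theorem for hypoelliptic differential equations driven by fractional Brownian motion (fBM) with Hurst parameter $H\in(1/4,1)$, where neither the Markov property nor the maximum principle is available. The target is an arbitrary closed set, and the codimension bound depends only on $H$, the number of vector fields and their step. For fBM itself we obtain, for every $H\in(0,1)$, a bound independent of the ambient dimension. In contrast, the Jones--Wolff theorem does not extend: for $H$ close to one, planar fBM has hitting distributions of dimension greater than one.
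\end{abstract}

\tableofcontents

\section{Introduction}

Consider the rough differential equation (RDE)
\begin{equation}\label{rde}
dY_t=\sum_{i=1}^dV_i(Y_t)\,dB^i_t,\qquad Y_0=y_0\in\R^N,
\end{equation}
where $B$ is a $d$-dimensional fBM with Hurst parameter $H\in(1/4,1)$. For a closed set $A$ not containing $y_0$, put
\[
\tau=\inf\{t\ge0:Y_t\in A\},\qquad \omega_A(E)=\P(\tau<\infty,\ Y_\tau\in E).
\]
Potential theory asks whether $A$ is hit, and where. For \eqref{rde}, the first question was studied by Baudoin--Nualart--Ouyang--Tindel \cite{BNOT} in the elliptic case and by Geng--Wang \cite{GW} in the equiregular hypoelliptic case. The estimates of \cite{GW} show that $Q-1/H$ is the critical dimension for being hit, where $Q$ is the homogeneous dimension. In particular, $\omega_A$ charges no set of smaller dimension. They give no upper bound on the dimension of $\omega_A$, since such a bound must come from the way some parts of $A$ shield others.

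For Brownian motion, $\omega_A$ is harmonic measure. Its dimension is one for simply connected planar domains (Makarov \cite{Mak}) and at most one for all planar domains (Jones--Wolff \cite{JW}). In $\R^N$ it is at most $N-\eps(N)$ (Bourgain \cite{Bou}), and in $\R^3$ it can exceed two (Wolff \cite{Wol}). Explicit values of $\eps(N)$ were found in \cite{BG,ABG}, and very recently values independent of $N$ in \cite{U1,U2}.

Benjamini--Shamov \cite{BS} asked whether the dimension drops for other processes, and pointed out that Bourgain's argument rests on the Markov property and the Harnack inequality. To our knowledge, for $H\ne1/2$ it was not known that $\omega_A$ is always singular to Lebesgue measure, even when $Y$ is a planar fBM. In this article we establish the dimension drop for the whole class of equations considered in \cite{GW}, without assuming equiregularity. The main result is Theorem \ref{T1}.

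\subsection{Dimension drop for hypoelliptic equations}

For a word $I=(i_1,\dots,i_k)$, write $V_I=[V_{i_1},[\cdots[V_{i_{k-1}},V_{i_k}]\cdots]]$.

\begin{hypothesis}\label{hyp}
The vector fields $V_i$ and all their derivatives are bounded. There are $l\ge1$ and $\lambda_0>0$ such that $\sum_{|I|\le l}\langle V_I(x),u\rangle^2\ge\lambda_0|u|^2$ for all $x,u\in\R^N$.
\end{hypothesis}

The \emph{control distance} $d(x,y)$ is the infimal length of a driving path which steers \eqref{rde} from $x$ to $y$. Its open balls are $B_d(x,r)$, and $|\cdot|$ denotes Lebesgue measure. The vector fields are \emph{equiregular} if $n_k=\dim\operatorname{span}\{V_I(x):|I|\le k\}$ is independent of $x$ for each $k$. In that case $Q=\sum_kk(n_k-n_{k-1})$, and $|B_d(x,r)|\asymp r^Q$ locally uniformly \cite[Lemma 20.17]{ABB}.

\begin{theorem}\label{T1}
Let $H\in(1/4,1)$ and assume Hypothesis \ref{hyp}. There is $\eps=\eps(H,d,l)>0$ such that, for every closed set $A$ and every $y_0\notin A$,
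\begin{equation}\label{main}
\limsup_{r\downarrow0}\ r^\eps\,\frac{\omega_A(B_d(x,r))}{|B_d(x,r)|}=\infty\qquad\text{for $\omega_A$-almost every }x.
\end{equation}
Consequently, $\omega_A$ is carried by a Borel set of Euclidean Hausdorff dimension at most $N-\eps/l$. In the equiregular case, this set has Hausdorff dimension at most $Q-\eps$ for the control distance.
\end{theorem}

\subsection{A bound independent of the dimension}

\begin{theorem}\label{T2}
For every $H\in(0,1)$ there is $\eps(H)>0$ with the following property. Let $Y=y_0+B$, where $B$ is an fBM in $\R^N$ and $N$ is arbitrary. For every closed $A\not\ni y_0$, the measure $\omega_A$ is carried by a Borel set of Hausdorff dimension at most $N-\eps(H)$.
\end{theorem}

The case $H=1/2$ is due to \cite{U1,U2}, where \cite{U1} obtains the value $2/3$. The theorem is new for all other $H$. We do not optimise our constants.

\subsection{Failure of the Jones--Wolff bound}

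One might expect $\eps=1$ in the plane, as for Brownian motion. This is false.

\begin{theorem}\label{T3}
There are $H_0<1$ and $c>0$ with the following property. Let $Y=y_0+B$, where $B$ is a planar fBM with $H\in(H_0,1)$. There is a compact self-similar set $A$ such that, for all $y_0\notin A$, the measure $\omega_A$ is nonzero and vanishes on every Borel set of Hausdorff dimension less than $1+c/|\log(1-H)|$.
\end{theorem}

\subsection{Summary of contributions}

\noindent(A) We keep Bourgain's alternative \cite{Bou}: locally, either the target has small content or it shields its own centre. We apply it along a trajectory, without comparing hitting measures from different starting points. If \eqref{main} fails, an entropy inequality shows that the target is nearly opaque at a positive proportion of the scales around $Y_\tau$. We then show that no trajectory crosses all these scales. Counting scales in this way follows the ideas of mean porosity \cite{KR} and local entropy averages \cite{HS}.

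\medskip\noindent(B) We prove a lower bound for the conditional law of $Y$ which also controls the memory of the noise at the time of arrival. It can therefore be iterated through the scales. No upper bound on densities is needed.

\medskip\noindent(C) For Theorem \ref{T2} we apply the same entropy inequality to Gaussian smoothing instead of cubes. A Gaussian H\"older inequality then decouples the scales with a constant independent of $N$.

\medskip\noindent\textbf{Organisation.} Section \ref{s2} collects the preliminary estimates, and Section \ref{s3} proves the conditional lower bound. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{s4}, \ref{s5} and \ref{s6}.

\section{Preliminaries}\label{s2}

Until the end of Section \ref{s4}, constants depend only on $H,d,l$ and on the parameters displayed. The exceptions are $C_V$ and thresholds for ``small'' scales, which may depend on the vector fields. Terms $O(1)$ are bounded as $n\to\infty$ and may depend on all other data.

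\subsection{Rough paths}

Fix $p=p(H)\in(1/H,4)$. For a weakly geometric $p$-rough path $\z$, let $\|\z\|$ be its homogeneous $p$-variation norm, $S_l(\z)$ its step-$l$ signature, and $T_g\z$ its translation by a continuous path $g$ of bounded variation. Let $\Pi(x,\z)$ be the endpoint of the solution driven by $\z$ from $x$. The free nilpotent Lie algebra $\mathfrak g$ of step $l$ over $\R^d$ carries dilations $\delta_\rho$ and the Carnot--Carath\'eodory norm $\|\cdot\|_{\CC}$. Put
\[
\Phi_x(u)=x+\sum_{k=1}^l\sum_{i_1,\dots,i_k}(V_{i_1}\cdots V_{i_k}\mathrm{Id})(x)\,(\exp u)^{i_1\cdots i_k},\qquad u\in\mathfrak g .
\]
We use the following facts from \cite[Chapters 9--11, 15]{FV}. Translation is continuous, and
\begin{gather}
\|\log S_l(\z)\|_{\CC}\le C\|\z\|,\qquad \|T_g\z\|\le C(\|\z\|+|g|_{1\text{-var}}),\label{R1}\\
|\Pi(x,\z)-\Phi_x(\log S_l(\z))|\le C_V\|\z\|^{l+1}\qquad\text{if }\|\z\|\le1.\label{R2}
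\end{gather}
Solutions are smooth in the initial point, with derivatives bounded in terms of $\|\z\|$ and the vector fields. The lift $\mathbf B$ of $B$ is the limit of piecewise linear approximations, and its norm has a Gaussian tail. We also use \cite[(3.22)]{KS}:
\begin{equation}\label{dist}
C_V^{-1}|x-y|\le d(x,y)\le C_V|x-y|^{1/l}\qquad\text{if }|x-y|\le1 .
\end{equation}

\subsection{The memory of fractional Brownian motion}

Write $B_t=c_H\int[(t-u)_+^{H-1/2}-(-u)_+^{H-1/2}]\,dW_u$, where $W$ is a two-sided Brownian motion. Let $\F_t$ be generated by the increments of $W$ up to time $t$. Set
\[
L^t_{t+v}=c_H\int_t^{t+v}(t+v-u)^{H-1/2}\,dW_u,\qquad w_v(u)=u^{H-3/2}-(u+v)^{H-3/2}.
\]
Integration by parts gives
\begin{equation}\label{dec}
B_{t+v}-B_t=L^t_{t+v}+c_H(H-\tfrac12)\int_0^\infty w_v(u)(W_t-W_{t-u})\,du .
\end{equation}
In the spirit of \cite{Hai}, we measure the memory at time $t$ and scale $s$ by a weighted norm of the past:
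\[
\Theta(t,s)=s^{-H}\int_0^\infty w_s(u)\,|W_t-W_{t-u}|\,du .
\]
Its law does not depend on $(t,s)$. Its mean $\theta$ is finite, and it has a Gaussian tail by Fernique's theorem.

Since $w_v(u)$ increases in $v$, the last term of \eqref{dec} is absolutely continuous in $v$, with variation at most $Cs^H\Theta(t,s)$ on $[0,s]$. Translating $\mathbf B$ by its negative defines a lift $\mathbf L^t$ of $L^t$. This lift is again a limit of piecewise linear approximations, so on $[t,t+v]$ it depends only on the increments of $W$ in that interval. By \eqref{R1}, the variable $v^{-H}\|\mathbf L^t\|_{[t,t+v]}$ has a Gaussian tail. Its law does not depend on $(t,v)$, and
\begin{equation}\label{BL}
\|\mathbf B\|_{[t,t+v]}\le C\big(\|\mathbf L^t\|_{[t,t+v]}+s^H\Theta(t,s)\big),\qquad v\le s.
\end{equation}

\begin{lemma}\label{forget}
If $t'\in[t+s/2,t+s]$ and $s'\le s$, then
\[
\Theta(t',s')\le\Theta^\circ+6(s'/s)^{1-H}\Theta(t,s),
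\]
where $\Theta^\circ$ is independent of $\F_t$ and $\E\Theta^\circ\le\theta$.
\end{lemma}

\begin{proof}
Define $\Theta^\circ$ as $\Theta(t',s')$ with $W_{t'-u}$ replaced by $W_{(t'-u)\vee t}$. With $v=t'-t$, the error is at most $(s')^{-H}\int_0^\infty w_{s'}(u+v)|W_t-W_{t-u}|\,du$. The mean value theorem gives $w_{s'}(u+v)\le2^{5/2}(s'/s)w_s(u)$.
\end{proof}

\begin{lemma}\label{LD}
Let $K\ge2$, $s_k=K^{-k}$ and $X_k(t)=\Theta(t-s_k,s_k)+s_k^{-H}\|\mathbf B\|_{[t-s_k,t]}$. There is $C_*=C_*(K)$ such that, for all $t$ and $n\ge1$,
\[
\P\Big(\sum_{k=n}^{2n-1}X_k(t)>C_*n\Big)\le K^{-3n}.
\]
\end{lemma}

\begin{proof}
For $k\in\mathbb Z$ let $J_k=[t-s_k,t-s_{k+1}]$ and
\[
\zeta_k=s_k^{-1/6}|W|_{1/3\text{-H\"ol};J_k}+s_k^{-H}\|\mathbf L^{t-s_k}\|_{J_k}.
\]
These variables are i.i.d.\ with Gaussian tails. One has
\[
|W_{t-s_k}-W_{t-s_k-u}|\le\zeta_{k-1}s_{k-1}^{1/6}(u\wedge s_{k-1})^{1/3}+\sum_{i\ge2}\zeta_{k-i}s_{k-i}^{1/2}\one_{\{u\ge s_{k-i+1}-s_k\}}.
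\]
Integrating against $w_{s_k}$ gives $\Theta(t-s_k,s_k)\le C(K)\sum_{i\ge1}K^{-(1-H)i}\zeta_{k-i}$. We combine this with \eqref{BL} and $\|\mathbf B\|_{[t-s_k,t]}\le\sum_{j\ge k}\|\mathbf B\|_{J_j}$. The result is $X_k(t)\le C(K)\sum_j\vartheta^{|j-k|}\zeta_j$ for some $\vartheta=\vartheta(K)<1$.

The sum in the lemma is therefore at most $\sum_ja_j\zeta_j$, with $0\le a_j\le C(K)$ and $\sum_ja_j\le C(K)n$. Its exponential has mean at most $e^{C'(K)n}$, and Markov's inequality applies.
\end{proof}

We also record a bound for repeated trials. Let $(\mathcal H_i)_{i\ge0}$ be a filtration, and let $O_i\in\mathcal H_i$ and $E_i\in\mathcal H_{i+1}$ be finitely many events with $\P(E_i|\mathcal H_i)\le q$ on $O_i$, where $0<q<1$. The products $\prod_{i<k}\one_{E_i}q^{-\one_{O_i}}$ form a supermartingale, so
\begin{equation}\label{trials}
\P(\text{all the $E_i$ and at least $M$ of the $O_i$ occur}\mid\mathcal H_0)\le q^M .
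\end{equation}

\subsection{An entropy inequality}\label{sent}

Let $(\G_k)_{k\ge k_0}$ be a filtration on a space with a measure $\mathsf m$ which is $\sigma$-finite on $\G_{k_0}$. Let $(f_k)$ be a martingale of probability densities such that
\[
f_k\le C_0e^{\delta k},\qquad0<\delta<\log2,\qquad\int f_{k_0}|\log f_{k_0}|\,d\mathsf m<\infty,
\]
for some finite $C_0$. For $\G_k$-measurable $X$, write $\langle X\rangle=\int Xf_k\,d\mathsf m$. Following the recursion in Frostman's lemma, define
\begin{equation}\label{rec}
h^{(n)}_n=C_0^{-1}e^{-\delta n}f_n,\qquad h_k^{(n)}=\min\big\{1,\,2\,\mathsf m(h^{(n)}_{k+1}|\G_k)\big\}\quad(k<n).
\end{equation}
Backward induction gives $h_k^{(n)}\ge C_0^{-1}e^{-\delta k}f_k$. Hence $h_k^{(n)}$ increases in $n$ to a limit $h_k$, which satisfies the same bound and the same recursion. Put
\[
\bar h_k=\mathsf m(h_{k+1}|\G_k)\le h_k,\qquad\Delta_k=\mathsf m\Big(\frac{f_{k+1}}{f_k}\log\frac{f_{k+1}}{f_k}\Big|\G_k\Big)\ge0,
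\]
where $\Delta_k$ is defined on $\{f_k>0\}$.

\begin{lemma}\label{ent}
One has $\sum_{k<n}\langle\Delta_k\rangle\le\delta n+O(1)$ and $\sum_{k<n}\langle1-\bar h_k\rangle\le2\delta n+O(1)$.
\end{lemma}

\begin{proof}
The first sum equals $\langle\log f_n\rangle-\langle\log f_{k_0}\rangle$. For the second, Jensen's inequality gives $\langle\log(h_{k+1}/f_{k+1})\rangle\le\langle\log(\bar h_k/f_k)\rangle$. Moreover,
\[
\log h_k-\log\bar h_k=\min\{\log2,-\log\bar h_k\}\ge\tfrac12(1-\bar h_k).
\]
Thus $\frac12\langle1-\bar h_k\rangle\le\langle\log(h_k/f_k)\rangle-\langle\log(h_{k+1}/f_{k+1})\rangle$. Sum over $k$, and use $h_{k_0}\le1$ and $h_n/f_n\ge C_0^{-1}e^{-\delta n}$.
\end{proof}

\section{A lower bound for the conditional law}\label{s3}

\subsection{A deterministic estimate}

We first show that a fixed family of perturbations spreads the endpoint over a control ball. The use of $\Phi_x$ follows \cite{KS,GOT}. Volume doubling is due to \cite{NSW}; we derive it again to obtain a constant independent of the vector fields.

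\begin{lemma}\label{geo}
Let $\nu=\dim\mathfrak g$. There are constants $\kappa,c,D>0$ and smooth paths $g_0,\dots,g_\nu:[0,1]\to\R^d$, vanishing near $0$, such that the following hold for all $y$ and all small $\rho$.
\begin{enumerate}
\item[(i)] $d(y,\Pi(y,\z))\le D\rho$ whenever $\|\z\|\le\rho$.
\item[(ii)] $|B_d(y,2\rho)|\le D|B_d(y,\rho)|$.
\item[(iii)] Let $\xi$ be uniform in the unit ball of $\R^\nu$ and $g_\xi=g_0+\sum_j\xi_jg_j$. For every deterministic $\z$ on $[0,1]$ with $\|\z\|\le\kappa\rho$ and every Borel set $E$,
\[
\P\big(\Pi(y,T_{\rho g_\xi}\z)\in E\big)\ge c\,\frac{|E\cap B_d(y,\kappa\rho/2)|}{|B_d(y,\kappa\rho)|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{R2} and \eqref{dist} to a shortest path with logarithmic signature $u$. For small $u$ this gives
\begin{equation}\label{move}
d(x,\Phi_x(u))\le\|u\|_{\CC}+C_V\|u\|_{\CC}^{1+1/l}\le2\|u\|_{\CC}.
\end{equation}
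Part (i) now follows from \eqref{R1}--\eqref{dist}.

\emph{Step 1: The controls.} By the usual proof of Chow's theorem, there are indices $i_j$ such that $(a_j)\mapsto\exp(a_1e_{i_1})\otimes\cdots\otimes\exp(a_\nu e_{i_\nu})$ has rank $\nu$ at some point $a^*$. Let $g_\xi$ follow the polygon with parameters $a^*+\eta\xi$, and then the reversal of the polygon with parameters $a^*$. We parametrise the edges smoothly, with pauses at the vertices. For a small fixed $\eta$, the map $\Psi(\xi)=\log S_l(g_\xi)$ is a diffeomorphism on the closed unit ball, and $\Psi(0)=0$.

By the inverse function theorem, there is $a>0$ with the following property. If $\|\widetilde\Psi-\Psi\|_{C^1}\le a$, then the law of $\widetilde\Psi(\xi)$ dominates $a\one_{\{\|u\|_{\CC}\le a\}}du$.

\emph{Step 2: Removing the Taylor remainder.} Put $r=\kappa\rho$, and let $d(x,y)<3r$. Concatenate a path of length less than $3r$ steering $x$ to $y$ with $T_{\rho g_\xi}\z$. Call the result $\delta_\rho\z_\xi$. The map $\Psi_1(\xi)=\log S_l(\z_\xi)$ is a polynomial of degree at most $l$. It tends to $\Psi$ pointwise as $\kappa\to0$, uniformly in the other data. We can thus fix $\kappa\le a$ such that $\|\Psi_1-\Psi\|_{C^1}\le a/2$.

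Keep $\z_\xi$ fixed and consider
\[
e(\sigma,\xi)=\Pi(x,\delta_\sigma\z_\xi)-\Phi_x(\delta_\sigma\Psi_1(\xi)),\qquad\sigma\in[0,1].
\]
Adding $\sigma,\xi$ to the RDE as constant state variables shows that $e$ has uniformly bounded derivatives of each order. By \eqref{R2}, its $\sigma$-derivatives of order at most $l$ vanish at $\sigma=0$. Hence $\|e(\rho,\cdot)\|_{C^1}\le C_V\rho^{l+1}$.

The differential of $\Phi_x$ at $0$ sends the bracket indexed by $I$ to $V_I(x)$, so it is surjective uniformly in $x$. For small $u,e$, the implicit function theorem gives maps $\Lambda_x(u,e)\in\mathfrak g$, bounded in $C^2$ uniformly in $x$, such that
\[
\Phi_x(u+\Lambda_x(u,e))=\Phi_x(u)+e,\qquad\Lambda_x(u,0)=0 .
\]
Put $\widetilde\Psi=\Psi_1+\delta_{1/\rho}\Lambda_x(\delta_\rho\Psi_1,e(\rho,\cdot))$. Then $\|\widetilde\Psi-\Psi_1\|_{C^1}\le C_V\rho$ and $\Pi(y,T_{\rho g_\xi}\z)=\Phi_x(\delta_\rho\widetilde\Psi(\xi))$. For small $\rho$, Step 1 yields
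\begin{equation}\label{dom}
\P\big(\Pi(y,T_{\rho g_\xi}\z)\in E\big)\ge a\int_{\|u\|_{\CC}\le\kappa/4}\one_E(\Phi_x(\delta_\rho u))\,du .
\end{equation}

\emph{Step 3: Averaging over $x$.} For $\|u\|_{\CC}\le\kappa/4$ and small $\rho$, the map $x\mapsto\Phi_x(\delta_\rho u)$ is a diffeomorphism of $\R^N$ with Jacobian in $[1/2,2]$. By \eqref{move}, it moves points by at most $r/2$. Let $d(x_0,y)<2r$, and average \eqref{dom} over $x\in B_d(x_0,r)$. We obtain
\[
\P\big(\Pi(y,T_{\rho g_\xi}\z)\in E\big)\ge c\,\frac{|E\cap B_d(x_0,r/2)|}{|B_d(x_0,r)|}.
\]
The choice $x_0=y$ proves (iii). For (ii), take $\z$ constant and $E=B_d(x_0,r/2)$, and integrate over $y\in B_d(x_0,2r)$. The flow $y\mapsto\Pi(y,\rho g_\xi)$ has Jacobian at least $1/2$, so the left side integrates to at most $2|E|$. Therefore $|B_d(x_0,2r)|\le(2/c)|B_d(x_0,r)|$.
\end{proof}

\subsection{The conditional estimate}

Put $R_0=4\theta+2$. In the next result, the memory at arrival is at most $R_0$ however large it was at departure.

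\begin{proposition}\label{doeb}
For every $R\ge1$ there are $c(R),K(R)>0$ with the following property. Let $s$ be small, depending on $R$. Let $t\ge0$, $t'\in[t+s/2,t+s]$ and $s'\le s/K(R)$. Then, on $\{\Theta(t,s)\le R\}$, for all Borel $E$,
\[
\P\big(Y_{t'}\in E,\ \Theta(t',s')\le R_0\,\big|\,\F_t\big)\ge c(R)\,\frac{|E\cap B_d(Y_t,3s^H)|}{|B_d(Y_t,3s^H)|}.
\]
\end{proposition}

\begin{proof}
Each $g_j$ is smooth and vanishes near $0$. Fractional differentiation therefore gives bounded functions $\psi_j$ with $g_j(u)=c_H\int_0^u(u-z)^{H-1/2}\psi_j(z)\,dz$ on $[0,1]$. Let $v=t'-t$ and $\psi_\xi=\psi_0+\sum_j\xi_j\psi_j$. For a suitable constant $R_1$, the event
\[
\mathcal A=\Big\{\Theta^\circ\le4\theta,\quad\|\mathbf L^t\|_{[t,t']}\le R_1v^H,\quad\max_j\Big|\int_t^{t'}v^{-1/2}\psi_j\big(\tfrac{u-t}v\big)\cdot dW_u\Big|\le R_1\Big\}
\]
has probability at least $1/2$. It is independent of $\F_t$. By \eqref{BL}, we can choose $\lambda=\lambda(R)$ so that $\rho=\lambda v^H$ satisfies $\kappa\rho\ge6s^H$, and $\|\mathbf B\|_{[t,t']}\le\kappa\rho$ on $\mathcal A\cap\{\Theta(t,s)\le R\}$.

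Shift $W$ by the path with derivative $\lambda v^{-1/2}\psi_\xi((u-t)/v)\one_{[t,t']}(u)$. This leaves the past unchanged. It translates $\mathbf B|_{[t,t']}$ by $\rho g_\xi$, up to a linear change of time. It changes $\Theta(t',s')$ by at most
\[
C\lambda\int_0^\infty w_1(u)\min\big\{u\sqrt{s'/v},\sqrt{v/s'}\big\}\,du .
\]
The minimum is at most $\sqrt u$, so this tends to zero with $s'/v$. By Lemma \ref{forget}, if $K(R)$ is large, the shifted value of $\Theta(t',s')$ is at most $R_0$ on $\mathcal A\cap\{\Theta(t,s)\le R\}$.

On $\mathcal A$, the Cameron--Martin weight of the shift is at least some $c'(R)>0$, for all $|\xi|\le1$. Averaging the Cameron--Martin formula over an independent $\xi$, we bound the probability in question from below by
\[
c'(R)\,\E\big[\one_{\mathcal A}\,\one_E\big(\Pi(Y_t,T_{\rho g_\xi}\mathbf B|_{[t,t']})\big)\,\big|\,\F_t\big].
\]
Integrate first in $\xi$, and apply Lemma \ref{geo}(iii) and (ii).
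\end{proof}

\section{Dimension drop for hypoelliptic equations}\label{s4}

Put $c_1(R)=c(R)D^{-4}$. Fix a multiple $K$ of $4$ such that
\[
K\ge K(R_0),\qquad K\ge6/c_1(R_0),\qquad b:=K^{-H}\le1/18 .
\]
Set $s_k=K^{-k}$ and $r_k=s_k^H=b^k$. The space $(\R^N,d)$ is proper. By \cite[Theorem 2.1]{KRS}, it has nested countable Borel partitions into \emph{cubes} such that each cube $U$ of level $k$ satisfies
\[
B_d(z_U,r_k/3)\subseteq U\subseteq B_d(z_U,3r_k/2)
\]
for some point $z_U$. We only use large levels $k\ge k_0$. By doubling, $|B_d(y,3r_k)|\le D^4|U|$ for $y\in U$, and there is a constant $\pi_0>0$ such that $|U'|\ge\pi_0|U|$ for each child $U'$ of $U$.

Suppose that \eqref{main} fails for some $\eps$ with $\delta:=\eps\log(1/b)<\log2$. There is then a compact set $F\subseteq A$ with $\omega_A(F)>0$ on which the quantity in \eqref{main} is uniformly bounded for small $r$. Choose $0<a<T$ such that $\{a\le\tau\le T,\ Y_\tau\in F\}$ has positive probability. Let $\mu$ be the law of $Y_\tau$ conditioned on this event.

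We apply Section \ref{sent} to Lebesgue measure and the filtration of cubes, with $f_k=\mu(U)/|U|$ on each cube $U$ of level $k$. The choice of $F$ gives $f_k\le C_0r_k^{-\eps}=C_0e^{\delta k}$. This defines $h_k^{(n)}$ and $h_k$. None of the constants chosen below depends on $\eps$, $\mu$ or $C_0$.

\subsection{Lower bounds for conditional hitting probabilities}

\begin{lemma}\label{hit}
For every $R\ge1$ there is $c_2(R)\in(0,1)$ such that, for large $k$ and all $t\ge0$,
\[
\P\big(Y([t,t+s_k])\cap A\ne\emptyset\,\big|\,\F_t\big)\ge c_2(R)\,h_k(Y_t)\qquad\text{on }\{\Theta(t,s_k)\le R\}.
\]
\end{lemma}

\begin{proof}
Let $K^j\ge K(R)$, $k+j\le n$ and $t'\in[t+s_k/2,t+s_k]$. Proposition \ref{doeb} and \eqref{rec} show that, on $\{\Theta(t,s_k)\le R\}$,
\begin{equation}\label{step}
\E\big[h^{(n)}_{k+j}(Y_{t'})\one_{\{\Theta(t',s_{k+j})\le R_0\}}\,\big|\,\F_t\big]\ge c_1(R)2^{-j}h_k^{(n)}(Y_t).
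\end{equation}
Fix $n$, and let $E(t,k)$ be the event that $Y$ comes within distance $3r_n$ of $A$ during $[t,t+s_k]$. We prove by downward induction on $k\le n$ that, for all $t\ge0$,
\begin{equation}\label{ind}
\P(E(t,k)\mid\F_t)\ge K^{-1}h_k^{(n)}(Y_t)\qquad\text{on }\{\Theta(t,s_k)\le R_0\}.
\end{equation}
This holds for $k=n$, because $h_n^{(n)}$ vanishes on cubes disjoint from $A$.

For the inductive step, let $t_i=t+is_{k+1}$ for $K/2\le i<K$, and put
\[
E_i=E(t_i,k+1)\in\F_{t_{i+1}},\qquad Z_i=h^{(n)}_{k+1}(Y_{t_i})\one_{\{\Theta(t_i,s_{k+1})\le R_0\}}\in[0,1].
\]
Let $P=\P(\bigcup_iE_i|\F_t)$. Split the union according to the first $E_i$ which occurs. The inductive hypothesis and \eqref{step} give
\[
P\ge\frac1K\sum_i\E\big[Z_i\one_{\bigcap_{j<i}E_j^c}\big|\F_t\big]\ge\frac1K\sum_i\big(\E[Z_i|\F_t]-P\big)\ge\frac{c_1(R_0)}4h_k^{(n)}(Y_t)-\frac P2 .
\]
Since $K\ge6/c_1(R_0)$, this proves \eqref{ind}.

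As $A$ is closed, letting $n\to\infty$ proves the lemma for $R=R_0$. For general $R$, apply this case at time $t'=t+s_k/2$ and level $k+j$, with $j=j(R)\ge1$, and use \eqref{step} in the limit $n\to\infty$.
\end{proof}

\begin{lemma}\label{opaque}
For all $R\ge1$ and $\eta\in(0,1)$ there are $R'>0$ and $m\ge1$ such that, for large $k$ and all $t\ge0$,
\[
\P\big(Y([t,t+3s_k/4])\cap A=\emptyset\,\big|\,\F_t\big)\le\eta
\]
on the event $O(t,k)=\{\Theta(t,s_k)\le R,\ h_{k+m}\ge1/2\text{ throughout }B_d(Y_t,R'r_k)\}$.
\end{lemma}

\begin{proof}
We condition on $\F_t$ and work on $O(t,k)$. By \eqref{BL} and Lemma \ref{geo}(i), we can choose $R'$ so that $Y$ leaves $B_d(Y_t,R'r_k)$ during $[t,t+s_k]$ with probability at most $\eta/3$.

Let $t_i=t+s_k/2+is_{k+m}$ for $0\le i<K^m/4$. By Lemma \ref{forget}, each $\Theta(t_i,s_{k+m})$ has conditional mean at most $\theta+6R$. Put $R_2=6(\theta+6R)/\eta$. By Markov's inequality, more than half of these variables exceed $R_2$ with probability at most $\eta/3$.

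Outside these two events, at least $K^m/8$ indices satisfy both $\Theta(t_i,s_{k+m})\le R_2$ and $h_{k+m}(Y_{t_i})\ge1/2$. By Lemma \ref{hit} and \eqref{trials}, the probability that this happens while $A$ is avoided is at most $(1-c_2(R_2)/2)^{K^m/8}$. This is less than $\eta/3$ for large $m$.
\end{proof}

\subsection{The proportion of screened scales}

Put $R=16C_*/\pi_0$, with $C_*\ge1$ from Lemma \ref{LD}, and choose $\eta$ with $\eta^{\pi_0/16}\le K^{-3}$. Take $R'$ and $m$ from Lemma \ref{opaque}. We call $x$ \emph{screened at level $k$} if $h_{k+m}\ge1/2$ throughout $B_d(x,(R'+DR)r_k)$. Let $F_n$ be the set of points screened at no fewer than $\pi_0n/8$ of the levels $n\le k<2n$.

\begin{lemma}\label{many}
There is a constant $\eps_0>0$ such that, if $\eps\le\eps_0$, then $\mu(F_n)\ge\pi_0/8$ for all large $n$.
\end{lemma}

\begin{proof}
Call a cube $U$ of level $k$ \emph{regular} if $\mu(U)>0$ and each child $U'$ satisfies
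\[
h_{k+1}|_{U'}\ge1/2,\qquad\mu(U')\ge\pi_0\mu(U)/2 .
\]
If the first condition fails, then $1-\bar h_k\ge\pi_0/2$ on $U$. If the second fails, Pinsker's inequality gives $\Delta_k\ge\pi_0^2/2$ on $U$. By Lemma \ref{ent}, the sum of $\mu(U)$ over the irregular cubes of levels below $n$ is at most $6\pi_0^{-2}\delta n+O(1)$.

Choose $m'$ with $b^{-m'}\ge6(R'+DR)$, and put $M=m+m'$. Call a cube \emph{solid} if it and all its descendants of depth less than $M$ are regular. Let $U$ be a cube of positive mass which is not solid. An irregular descendant of $U$ of least depth, possibly $U$ itself, has mass at least $(\pi_0/2)^M\mu(U)$. Each irregular cube arises in this way from at most $M$ cubes. So the sum of $\mu(U)$ over the non-solid cubes of levels below $2n$ is at most
\[
12M(2/\pi_0)^M\pi_0^{-2}\,\delta n+O(1).
\]
We choose $\eps_0$ so that this is at most $n/2$ for large $n$.

Let $U$ be solid of level $k-m'$. Then $h_{k+m}\ge1/2$ on $U$. If $x$ belongs to the child containing $z_U$, then $B_d(x,r_{k-m'}/6)\subseteq U$, so $x$ is screened at level $k$. This child has mass at least $\pi_0\mu(U)/2$. Hence the number of screened levels in $[n,2n)$ has $\mu$-mean at least $\pi_0n/4$. This number is at most $n$, and the lemma follows.
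\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Let $\eps\le\eps_0$, with $\delta<\log 2$. Suppose that $a\le\tau\le T$ and $Y_\tau\in F_n$, with $n$ large. Let $t\in s_{2n}\mathbb Z$ satisfy $t-s_{2n}<\tau\le t$. There are $O(K^{2n})$ possible values of $t$. By Lemma \ref{LD}, outside an event of probability $O(K^{-n})$, all of them satisfy $\sum_{k=n}^{2n-1}X_k(t)\le C_*n$. In that case $X_k(t)>R$ for at most $\pi_0n/16$ of these levels.

There are then at least $\pi_0n/16$ levels $k\in[n,2n)$ at which $Y_\tau$ is screened and $X_k(t)\le R$. At each of them, Lemma \ref{geo}(i) gives $d(Y_{t-s_k},Y_\tau)\le DRr_k$, so $O(t-s_k,k)$ occurs. On the other hand, the intervals $[t-s_k,t-s_{k+1}]$, $n\le k<2n$, all precede $\tau$. Thus $Y$ avoids $A$ on each of them.

For a fixed deterministic $t$, Lemma \ref{opaque} and \eqref{trials} bound the probability of these last two properties by $\eta^{\pi_0n/16}\le K^{-3n}$. Summing over $t$ gives
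\[
\P(a\le\tau\le T,\ Y_\tau\in F_n)=O(K^{-n}).
\]
Hence $\mu(F_n)\to0$, contrary to Lemma \ref{many}. This proves \eqref{main}.

Let $S$ be the Borel set on which \eqref{main} holds. By the $5r$-covering lemma, $S$ is covered by balls $B_d(x_i,5\rho_i)$ of arbitrarily small radii, where $x_i\in S$, the balls $B_d(x_i,\rho_i)$ are disjoint, and
\[
\sum_i\rho_i^{-\eps}|B_d(x_i,\rho_i)|\le\sum_i\omega_A(B_d(x_i,\rho_i))\le1 .
\]
In the equiregular case, applying this to bounded parts of $S$ bounds the dimension by $Q-\eps$. In general, \eqref{dist} and doubling show that $B_d(x_i,5\rho_i)$ is covered by $C_V\rho_i^{-lN}|B_d(x_i,\rho_i)|$ Euclidean balls of radius $\rho_i^l$. Thus $S$ has finite Euclidean Hausdorff measure of dimension $N-\eps/l$. \qed

\section{A bound independent of the dimension}\label{s5}

From now on $Y=y_0+B$ in $\R^N$, with $H\in(0,1)$, and $d$ is the Euclidean distance. Put $\sigma_j=4^{-j}$ and $I_j=[\sigma_j,2\sigma_j]$.

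\subsection{Decoupling and time reversal}

\begin{lemma}\label{gauss}
(i) Let $I\subset(0,\infty)$ be a compact interval and let $r>0$ be small. On $I$ one can realise $B_t=rZ+B'_t$, where $Z$ is a standard Gaussian vector and $B'$ is an independent centred Gaussian process with i.i.d.\ components. For $I=I_j$, any $r\le c_0(H)\sigma_j^H$ is allowed.

(ii) There is $\beta=\beta(H)\ge1$ such that $\P(\bigcap_jE_j)\le\prod_j\P(E_j)^{1/\beta}$ for any finite family of events $E_j\in\sigma(B_t:t\in I_j)$.
\end{lemma}

\begin{proof}
(i) A smooth function compactly supported in $(0,\infty)$ and equal to one on $I$ belongs to the Cameron--Martin space of $B^1$. Hence $r^2(\sum a_i)^2\le\operatorname{Var}(\sum a_iB^1_{t_i})$ for small $r$ and all $t_i\in I$. Subtracting $r^2$ from the covariance therefore leaves a covariance. The last assertion follows by scaling.

(ii) The stationary process $e^{-Hu}B^1_{e^u}$ has spectral density proportional to
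\[
\frac{|\Gamma(1-H+i\lambda)|^2}{(H^2+\lambda^2)\,|\Gamma(1/2+i\lambda)|^2}\asymp(1+\lambda^2)^{-\gamma},\qquad\gamma=H+\tfrac12;
\]
see \cite{NP}. The variance of its integral against a finitely supported signed measure is thus comparable to the squared Sobolev norm of order $-\gamma$ of that measure.

The intervals $\log I_j$ are equally spaced and disjoint. Choose disjointly supported translates $\chi_j$ of one smooth cutoff, with $\chi_j=1$ on $\log I_j$. The inequality $\sum_j\|\chi_jf\|^2\le C\|f\|^2$ holds in the Sobolev norms of orders $0$ and $2$, and hence of order $\gamma$. By duality,
\[
\operatorname{Var}\Big(\sum_jG_j\Big)\le\beta(H)\sum_j\operatorname{Var}(G_j)
\]
whenever $G_j$ is a finite linear combination of values of $B^1$ on $I_j$. The components are independent, so the same holds for $B$ with the same $\beta$.

By \cite[Theorem 1(i)]{CDP}, if the covariance of jointly Gaussian centred vectors $X_j$ is at most $\beta$ times its block diagonal, then $\E\prod_j\phi_j(X_j)\le\prod_j\|\phi_j(X_j)\|_\beta$ for $\phi_j\ge0$. This proves (ii) for events depending on finitely many times. The general case follows by approximation.
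\end{proof}

Fix $0<a<T$, and put
\[
\omega^{a,T}(E)=\P(a\le\tau\le T,\ Y_\tau\in E),\qquad S(y)=\P(y+B_u\notin A\text{ for all }u\in[0,a/4]).
\]

\begin{lemma}\label{rev}
Let $E^\rho$ be the closed $\rho$-neighbourhood of a Borel set $E$. For $0<s<a/2$ and $\rho>0$,
\[
\omega^{a,T}(E)\le\frac Cs\Big(\int_{E^\rho}S(y)\,dy+e^{-\rho^2/(Cs^{2H})}\Big),\qquad C=C(a,T,N,H).
\]
\end{lemma}

\begin{proof}
Let $t\in s\mathbb Z\cap[a/2,T]$, and suppose that $\tau\in(t,t+s]$ and $Y_\tau\in E$. If the oscillation of $B$ on $[t,t+s]$ is at most $\rho$, then $Y_t\in E^\rho$ and $Y$ avoids $A$ on $[t-a/4,t]$. The opposite case gives the exponential term.

Use Lemma \ref{gauss}(i) on $[a/4,T]$. Given $B'$, the increments of $Y$ are known and $Y_t$ has a bounded density. Since $(B_{t-u}-B_t)_u$ is an fBM, the first case has probability at most $C\int_{E^\rho}S$. Now sum over $t$.
\end{proof}

\subsection{Avoidance at a typical scale}

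\begin{proposition}\label{avoid}
Let $\mu$ be a probability measure on a compact set $F$ with $\sup_{x,r}r^{\eps-N}\mu(B_d(x,r))<\infty$. Put $q_j(x)=\P((x+B(I_j))\cap F=\emptyset)$. Let $\ell$ be an integer such that $b=4^{-\ell H}\le\min\{1/8,c_0/2\}$, and suppose $\delta=\eps\log(1/b)<\log2$. Then
\[
\limsup_{n\to\infty}\frac1n\sum_{j=1}^n\int q_j\,d\mu\le12\delta+\frac{192\,b}{1-H}.
\]
\end{proposition}

\begin{proof}
Fix $i\in\{0,\dots,\ell-1\}$, and write $j=i+\ell k$ and $r_k=2b\sigma_j^H$ for $k\ge0$. Let $u_k$ be the density of $\mu*\mathcal N(0,r_k^2I)$, so that $\sup u_k=O(r_k^{-\eps})$. Under a measure $\mathsf m$, let $Z_0$ have Lebesgue measure as its distribution and let $Z_{k+1}=Z_k+G_k$, with independent $G_k\sim\mathcal N(0,(r_k^2-r_{k+1}^2)I)$. Section \ref{sent} applies to $f_k=u_k(Z_k)$ and the natural filtration. The variables $h_k^{(n)}$ and $h_k$ depend only on $Z_k$, and we regard them as functions on $\R^N$. Below, $\|\cdot\|$ is the norm of $L^2(\R^N)$.

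\emph{Step 1: A Poincar\'e inequality.} Let $g\in L^2$ be bounded and vanish near $F$. Put $\mathcal E(g)=\int|\xi||\hat g(\xi)|^2d\xi$, with the unitary Fourier transform. We claim that
\begin{equation}\label{poin}
\|g\sqrt{h_k}\|\le4\sqrt{r_k\mathcal E(g)}.
\end{equation}
Fix $n$, and let $a_k^2=\int g^2h_k^{(n)}$. By \eqref{rec}, $a_k^2\le2\E\int g(z-G_k)^2h^{(n)}_{k+1}(z)\,dz$. By Plancherel's theorem, $\E\|g(\cdot-G_k)-g\|^2\le2r_k\mathcal E(g)$. Therefore
\[
a_k\le\sqrt2\,a_{k+1}+2\sqrt{r_k\mathcal E(g)}.
\]
The mass of $u_n$ outside a fixed neighbourhood of $F$ decays faster than exponentially in $n$, so $2^{n/2}a_n\to0$. Iterating and using $\sum_{m\ge0}(2b)^{m/2}\le2$ proves \eqref{poin}.

\emph{Step 2: Approximate translation invariance.} Fix $k\ge1$ and put $\varphi=\sqrt{u_k}$. Decompose $B=r_kZ+B'$ on $I_j$. The quantity $\langle\Delta_{k-1}\rangle$ is the mean relative entropy of $u_k(\cdot+G_{k-1})$ with respect to $u_{k-1}$. It therefore bounds $\E\|\varphi(\cdot+G_{k-1})-\sqrt{u_{k-1}}\|^2$. With an independent copy $G'$ of $G_{k-1}$, we get
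\[
\E\|\varphi(\cdot+G_{k-1}-G')-\varphi\|^2\le2\langle\Delta_{k-1}\rangle .
\]
By Plancherel's theorem, the left side increases with the variance of the Gaussian shift. That variance is $8(1-b^2)\sigma_j^{2H}$ per coordinate, while $B'_t$ has variance at most $4\sigma_j^{2H}$. Hence
\begin{equation}\label{inv}
\E\|\varphi(\cdot+B'_t)-\varphi\|^2\le2\langle\Delta_{k-1}\rangle,\qquad t\in I_j .
\end{equation}

\emph{Step 3: The test function.} For $\rho>0$, let $\chi(y)$ be the random indicator that $y+B'(I_j)$ has distance at least $\rho$ from $F$. Put
\[
q=\E\|\varphi\chi\|^2,\qquad g(z)=\E\,\frac1{\sigma_j}\int_{I_j}(\varphi\chi)(z-B'_t)\,dt .
\]
Then $g$ is bounded, vanishes near $F$, and satisfies $\|g\|^2\le q$. Since $e^{-x^2/2}\le1/x$,
\[
\E\Big|\frac1{\sigma_j}\int_{I_j}e^{-i\xi\cdot B'_t}dt\Big|^2=\frac1{\sigma_j^2}\iint_{I_j^2}e^{-|t-t'|^{2H}|\xi|^2/2}\,dt\,dt'\le\frac2{(1-H)\sigma_j^H|\xi|}.
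\]
Applying the Cauchy--Schwarz inequality to the expectation in $\hat g(\xi)$ now gives $r_k\mathcal E(g)\le4bq/(1-H)$.

We estimate $\int g\varphi$ from below by \eqref{inv}. For an upper bound, we write $\varphi=\varphi\sqrt{h_k}+\varphi(1-\sqrt{h_k})$ and use \eqref{poin}. This gives
\[
q-\sqrt{2q\langle\Delta_{k-1}\rangle}\le\int g\varphi\le8\sqrt{\frac{bq}{1-H}}+\sqrt{q\langle1-h_k\rangle}.
\]
As $\rho\downarrow0$, the number $q$ increases to $\int q_j\,d\mu$. Consequently,
\[
\int q_j\,d\mu\le6\langle\Delta_{k-1}\rangle+3\langle1-h_k\rangle+\frac{192\,b}{1-H}.
\]
Sum over $k$ using Lemma \ref{ent}, and then over $i$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

Choose $\eta>0$ with $(2\eta)^{1/(2\beta)}\le1/65$. Next choose $\ell$, and then $\eps$, so that the bound in Proposition \ref{avoid} is at most $\eta/4$. All three depend only on $H$.

We prove \eqref{main} with this $\eps$; the dimension bound follows by covering as before. If \eqref{main} fails, the construction at the start of Section \ref{s4} gives $a,T$, a compact $F\subseteq A$, and a multiple $\mu$ of $\omega^{a,T}|_F$ to which Proposition \ref{avoid} applies. Let $F_n$ be the set of $x\in F$ such that $q_j(x)\le\eta$ for at least $n/2$ indices $j\le n$. By Markov's inequality, $\mu(F_n)\ge1/3$ for large $n$.

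Lemma \ref{gauss}(i) gives $|q_j(x)-q_j(y)|\le|x-y|/(c_0\sigma_j^H)$. Put $\rho=\sigma_{2n}^H$. For large $n$, every $y\in F_n^\rho$ thus has $q_j(y)\le2\eta$ for at least $n/2$ indices. All but boundedly many of the $I_j$ lie in $[0,a/4]$. By Lemma \ref{gauss}(ii), $S(y)=O(65^{-n})$ uniformly on $F_n^\rho$. Lemma \ref{rev} with $s=\sigma_{3n}=64^{-n}$ gives $\mu(F_n)\to0$, a contradiction. \qed

\section{Failure of the Jones--Wolff bound}\label{s6}

Let $N=2$, and let $H$ be close to one. The constants $c,c_*,C$ in this section are absolute.

\subsection{The target}

Put $K=256$. Choose a multiple $M$ of $K$ between $(1-H)^{-10}$ and $2(1-H)^{-10}$, and set $\Lambda=M^{1/10}$ and $r_j=M^{-j}$. A \emph{letter} is a pair $(i,e)$ with $i\in\{0,\dots,M-1\}$, where either $e=0$, or $e=\pm1$ and $K$ divides $i$. Let $A$ be the attractor of the maps
\[
\psi_{i,e}(x)=x/M+(i/M,\ eM^{-1/2}).
\]
Then $[0,1]\times\{0\}\subseteq A\subseteq[0,1]\times[-2M^{-1/2},2M^{-1/2}]$. Since $A$ contains a segment and fBM has full support, $\omega_A\ne0$.

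A word $w$ of length $j$ determines a \emph{cell} $\psi_w(A)$. The cell contains a horizontal base segment of length $r_j$. At distance $\ell_j=M^{-1/2}r_j$ above and below the base, it contains two \emph{fences}. Each fence consists of segments of length $r_{j+1}$, repeated with period $Kr_{j+1}$.

A letter is \emph{protected} if $e=0$ and $M/K\le i<M-M/K$. There are $4M/K$ other letters. A word is \emph{exceptional} if more than half of its letters are unprotected. The number of exceptional words of length $n$ is at most
\begin{equation}\label{count}
2^n(4M/K)^{n/2}M^{n/2}=(M/4)^n .
\end{equation}

\begin{lemma}\label{fence}
There is $c_*>0$ such that the following holds for large $n$. If $x$ lies in a non-exceptional cell of length $n$ and $|y-x|\le2nr_n$, then $S(y)\le4e^{-c_*n}$.
\end{lemma}

\begin{proof}
Let $J$ be the set of $j\in[n/10,9n/10]$ such that the $(j+1)$st letter is protected. Then $|J|\ge n/4$. For $j\in J$, consider the ancestor cell of length $j$. For large $n$, the height of $y$ is within $\ell_j/2$ of its base. The first coordinate of $y$ lies between the ends of that base, at least $r_j/(2K)$ from each. Let $T_j$ be the first time at which $y^2+B^2$ reaches the height of one of its fences.

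\emph{Step 1: Most crossings are typical.} Put $u_j=(\ell_j/\Lambda)^{1/H}$, $v_j=(\Lambda\ell_j)^{1/H}$ and $\alpha=1/(100K)$. Consider the events
\[
\text{(a) }\sup_{[0,u_j]}|B^2|\ge\tfrac\Lambda2u_j^H,\qquad\text{(b) }|B^2_{v_j}|\le\tfrac2\Lambda v_j^H,\qquad\text{(c) }\sup_{[0,v_j]}|B^1|\ge\Lambda v_j^H .
\]
We claim that, for each type, the probability that it occurs for at least $\alpha n$ indices $j\le n$ is at most $e^{-n}$.

For (a), consider $\sum_{j=1}^nu_j^{-H}\sup_{[0,u_j]}|B^2|$. Its mean is at most $2n$, by Sudakov--Fernique comparison with Brownian motion. For $H\ge1/2$, the covariance of fBM at times $u\le v$ is nonnegative, increasing in both times, and at most $\frac32uv^{2H-1}$. The sum is therefore the supremum of a centred Gaussian family with variances at most $Cn/(1-H)$. By Gaussian concentration, it exceeds $\alpha n\Lambda/2$ with probability at most $e^{-c\Lambda^2(1-H)n}\le e^{-n}$. The proof for (c) is the same.

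For (b), use \eqref{dec} and $c_H^2=\Gamma(2H+1)\sin(\pi H)/\Gamma(H+1/2)^2$. They give
\begin{equation}\label{lnd}
\operatorname{Var}(B^i_t\mid B^i_u,\ u\le t/2)\ge(1-H)t^{2H}/4 .
\end{equation}
Given the path up to $v_{j+1}$, the event (b) thus has probability at most $C\sqrt{1-H}$. The required probability is at most $2^n(C\sqrt{1-H})^{\alpha n}\le e^{-n}$. This proves the claim.

\emph{Step 2: Typical crossings may hit a fence.} Let $J'$ be the set of $j\in J$ for which neither (a) nor (b) occurs. With probability at least $1-2e^{-n}$, we have $|J'|\ge n/5$. Condition on such a path $B^2$, which determines $J'$ and the $T_j$. For $j\in J'$ one has $u_j<T_j\le v_j$ and $v_{j+1}\le u_j/2$.

Reveal $B^1$ at these times in chronological order. By \eqref{lnd}, the conditional standard deviation at $T_j$ is at least
\[
\frac{\sqrt{1-H}\,\ell_j}{2\Lambda}\ge Kr_{j+1}.
\]
By Poisson summation, a Gaussian with standard deviation at least $P$ has density at least $1/(2P)$ modulo $P$. Hence, with conditional probability at least $1/(2K)$, the point $y+B_{T_j}$ lies on the periodic extension of a fence.

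By Chernoff's bound, this happens at least $\alpha n$ times, except with probability $e^{-cn}$. Outside a further event of probability $e^{-n}$, the event (c) fails at one of these indices $j$. Then $|B^1_{T_j}|<\Lambda^2\ell_j\le r_j/(2K)$, so $y+B_{T_j}$ lies on the fence itself. For large $n$ we also have $T_j\le a/4$. This proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

Fix $0<a<T$. Apply Lemma \ref{rev} with $E=B_d(x,2r_n)$, $s=r_n^{1/H}$ and $\rho=nr_n$. The exponential term decays faster than any geometric sequence.

The bound $S\le1$ shows that each cell of length $n$ has mass $O(n^2r_n^{2-1/H})$. By \eqref{count}, the exceptional cells have total mass $O(n^2(M^{1/H-1}/4)^n)$. This is summable, since $M^{1/H-1}\to1$ as $H\to1$. By the Borel--Cantelli lemma, $\omega^{a,T}$-almost every $x$ lies in a non-exceptional cell of length $n$ for all large $n$. For these $x$, Lemma \ref{fence} gives
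\[
\omega^{a,T}(B_d(x,2r_n))=O\big(n^2r_n^{2-1/H}e^{-c_*n}\big).
\]
The lower local dimension of $\omega^{a,T}$ is therefore almost everywhere at least
\[
2-\frac1H+\frac{c_*}{\log M}\ge1+\frac c{|\log(1-H)|}
\]
when $H$ is close to one. By the mass distribution principle, $\omega^{a,T}$ vanishes on Borel sets of smaller dimension. Letting $a\downarrow0$ and $T\uparrow\infty$ completes the proof. \qed

\end{document}
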